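\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\DeclareMathOperator{\R}{Re}
\DeclareMathOperator{\I}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ep}{\varepsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\av}[1]{\langle #1\rangle_j}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Optimal energy decay on the torus]{Optimal rates of energy decay for waves on the torus with general damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the optimal rate of decay for damped waves on a flat two-dimensional torus in terms of the regularity of the damping alone. For every non-zero damping of class $C^\beta$, $\beta\ge4/5$, classical solutions decay at least as fast as $t^{-(\beta+2)/(\beta+3)}$, and this rate is best possible. We assume no symmetry, nothing about the shape of the damped region and no bound on the gradient of the damping in terms of the damping itself. In particular, every non-zero smooth damping gives the rate $t^{-1+\ep}$. We also obtain the exact rate $t^{-5/7}$ for the indicator function of a small disc, and we show that a $C^2$ damping produces the same resolvent growth as its averages along closed geodesics. The proofs combine a decoupling of Fourier modes with a sublevel set estimate for ordinary differential equations.
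\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The quantified Ingham-Karamata theorem converts a resolvent bound for the generator of a semigroup into a rate of decay, and the main motivation for it has been the study of damped waves; see the survey \cite{CST20}. The abstract theory is known to be sharp. Batty and Duyckaerts \cite{BD08} found a rate which is valid on all Banach spaces. Its optimality was proved by Borichev and Tomilov \cite{BT10} for polynomial resolvent growth, and by Debruyne and Seifert \cite{DS19} without any lower bound on the growth. On Hilbert spaces one has the following more precise statement, whose two parts are taken from \cite{BT10} and \cite{BD08}, respectively.

\begin{thm}\label{thm:BT}
Let $A$ generate a bounded $C_0$-semigroup $(T(t))_{t\ge0}$ on a Hilbert space, and suppose that $\sigma(A)\cap i\RR=\emptyset$. Let $M(s)=\sup_{|\lambda|\le s}\|R(i\lambda,A)\|$ and $a>0$. If $M(s)=O(s^a)$ as $s\to\infty$, then $\|T(t)A\inv\|=O(t^{-1/a})$ as $t\to\infty$. If $M(s)\gtrsim s^a$ for large $s$, then $\|T(t)A\inv\|\gtrsim t^{-1/a}$ for large $t$.
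\end{thm}

The extremal examples in \cite{DS19} are shift semigroups built for the purpose. For waves the corresponding optimality problem is to find the largest growth $M$ which a given class of dampings can produce. The basic test case is the equation
\begin{equation}\label{eq:wave}
\partial_t^2U-\Delta U+b\,\partial_tU=0
\end{equation}
on a flat torus $\TT=\RR^2/\Gamma$, where $\Gamma$ is a lattice. By a \emph{damping} we mean a bounded Borel function $b\colon\TT\to[0,\infty)$ which is bounded away from zero on some non-empty open set. The operator $A(u_1,u_2)=(u_2,\Delta u_1-bu_2)$ generates a contraction semigroup $(T(t))_{t\ge0}$ on the energy space $(H^1(\TT)/\CC)\times L^2(\TT)$, and $\|T(t)A\inv\|$ measures the decay of the square root of the energy of classical solutions of \eqref{eq:wave}. We have $\sigma(A)\cap i\RR=\emptyset$, the operator
$$P_\lambda=-\Delta-\lambda^2+i\lambda b$$
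is invertible on $L^2(\TT)$ for $\lambda\ge1$, and
\begin{equation}\label{eq:RP}
\lambda\|P_\lambda\inv\|\lesssim\|R(\pm i\lambda,A)\|\lesssim1+\lambda\|P_\lambda\inv\|,\quad\lambda\ge1;
\end{equation}
see \cite[Section~4]{AL14}. We write $M_b$ for the function $M$ of Theorem~\ref{thm:BT} in this case. If $b$ is continuous and every geodesic meets the set $\{b>0\}$, then $M_b$ is bounded and the decay is exponential \cite{RT74}.

Anantharaman and L\'eautaud \cite{AL14} proved that every damping gives the rate $t^{-1/2}$, and that no rate faster than $t\inv$ is possible if some geodesic misses the support of $b$. They asked how the true rate depends on $b$. For general dampings on the standard torus, Deng \cite{De26} has recently improved the upper bound to $o(t^{-1/2})$. All the better exponents we know of require structural assumptions of one of two kinds. The first is an inequality $|\nabla b|\lesssim b^{1-\delta}$ for a small $\delta>0$, together with several derivatives. This leads to rates close to $t\inv$ \cite{BH07,AL14}, but smoothness does not imply it: it fails for every $\delta<1/2$ as soon as $b$ has a single zero of order two. Sun \cite{Su23} used inequalities of this type to find the exact rate for dampings which behave like $\dist(\cdot,\partial\Omega)^\gamma$, $\gamma>4$, in a strictly convex region $\Omega$; see \cite{DKP25} for further shapes. The second kind of assumption is that $b$ depends on one coordinate only. For the indicator function of a strip the exact rate is $t^{-2/3}$, by results of Nonnenmacher \cite[Appendix~B]{AL14} and Stahn \cite{St17}. For a damping which vanishes like $x_+^\beta$ at the edges of a strip it is $t^{-(\beta+2)/(\beta+3)}$, by results of Kleinhenz \cite{Kl19} and of Datchev and Kleinhenz \cite{DK20}. For smooth dampings which depend on one coordinate and are sums of squares, Kleinhenz \cite{Kl22} obtained the rate $t^{-4/5+\ep}$ without a gradient inequality.

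The aim of this paper is to remove both kinds of assumption. Our main result, Theorem~\ref{thm:main}, states that
$$\|T(t)A\inv\|=O\big(t^{-(\beta+2)/(\beta+3)}\big),\quad t\to\infty,$$
for \emph{every} damping $b\in C^\beta(\TT)$ with $\beta\ge4/5$. The model dampings of \cite{Kl19} are therefore the worst in their regularity class. The optimal rate for Lipschitz dampings is $t^{-3/4}$, and every smooth damping gives the rate $t^{-1+\ep}$ for all $\ep>0$. We also gain a power over $t^{-1/2}$ for every H\"older continuous damping. Theorem~\ref{thm:disc} deals with discontinuous dampings. It gives the rate $t^{-2/3+\ep}$ for the indicator function of any open set bounded by finitely many rectifiable curves. For a disc which leaves a closed geodesic undamped it gives the exact rate $t^{-5/7}$, and it extends Sun's formula for discs to all $\gamma\ge0$. Finally, Theorem~\ref{thm:av} describes individual dampings rather than the worst case. It shows that for any $b\in C^2(\TT)$ the function $M_b$ is determined, up to a constant factor, by the averages of $b$ along finitely many families of closed geodesics.

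Averaging along closed geodesics is also central to \cite{AL14,Su23,DKP25}, where it rests on second microlocalisation or on normal forms, and hence on bounds for derivatives of $b$. We proceed differently. For each relevant direction only one Fourier mode along the geodesics can be large, and it is separated from the other modes by a gap of order $\lambda^{1/2}$ in the transversal frequency. We isolate this mode by a convolution at scale $\lambda^{-1/2}$, which only requires us to compare $b$ with its infimum over small discs. The outcome, Theorem~\ref{thm:red}, is a differential inequality in one variable. We handle it in Lemma~\ref{lem:ode}, where a sublevel set estimate for the solution takes the place of a gradient inequality for the damping. These results occupy Section~\ref{sec:prelim}, and the decay theorems are proved in Section~\ref{sec:main}. Our use of a one-dimensional energy is close to the Morawetz arguments of \cite{DK20}, our critical intervals are modelled on the Fefferman-Phong stopping time \cite{Fe83}, and our treatment of the remaining modes is in the spirit of Ingham-type inequalities such as those in \cite{Ja90}.

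We write $x\lesssim y$ if $x\le Cy$ for a constant $C>0$, and $x\asymp y$ if $x\lesssim y\lesssim x$. Constants may depend on the torus, on the damping and on fixed exponents, but never on $\lambda$ or on the functions being estimated. If $\beta=m+\theta$ with $m\ge0$ an integer and $0<\theta\le1$, then $C^\beta$ consists of the functions whose derivatives of order $m$ are H\"older continuous with exponent $\theta$. Thus for integers $\beta$ we use $C^\beta$ to denote the larger space $W^{\beta,\infty}$. Integrals without limits are means over the torus or over a period, and $\|\cdot\|$ is the corresponding $L^2$-norm or operator norm.

\section{Preliminary results}\label{sec:prelim}

We start with the one-dimensional estimate. Fix $p>0$ and $c\in(0,1)$. Let $0<\ell\le\min\{1,p\}$, and let $V,V_1\ge0$ be bounded $p$-periodic functions. A compact interval of length $h\in(0,\ell]$ is called \emph{critical} if $V\le h^{-2}$ on the whole interval and $V_1\ge ch^{-2}$ on a subinterval of length $ch$. The pair $(V,V_1)$ is called \emph{$\ell$-admissible} if every point of $\RR$ either lies in a critical interval, or is joined to a point of a critical interval of length exactly $\ell$ by an interval of length at most $p$ on which $V\le\ell^{-2}$.

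\begin{lem}\label{lem:ode}
Let $(V,V_1)$ be $\ell$-admissible, let $V_2,V_3,f,g\ge0$ be $p$-periodic functions, and let $E\in\RR$, $B,\Theta\ge0$ and $K\ge1$. Suppose that $v\in H^2_{\mathrm{loc}}(\RR)$ satisfies $v(\cdot+p)=\zeta v$ for some constant $\zeta$ of modulus one, and that
\begin{gather*}
|v''+Ev|\le f+V^{1/2}g,\qquad V\le V_1+V_2+V_3,\qquad V_2\le B,\\
\int g^2+\int V_1|v|^2\le\Theta,\qquad\int V_2|v|^2\le K\Theta,\qquad\int V_3\le K.
\end{gather*}
Then
\begin{equation}\label{eq:ode}
\sup|v|^2\lesssim\|f\|^2+\Lambda\Theta,\quad\text{where}\quad\Lambda=\ell\inv+K+B^{1/2}K^{1/4}.
\end{equation}
The implicit constant depends only on $p$ and $c$.
\end{lem}

\begin{proof}
Let $F=v''+Ev$. If $E<-1$, then integration by parts gives $\|v'\|^2+\|v\|^2\le\int|F||v|$, and hence
$$\sup|v|^2\lesssim\|f\|\sup|v|+\Theta^{1/2}\big(K\Theta+K\sup|v|^2\big)^{1/2}.$$
This implies \eqref{eq:ode}. From now on we assume that $E\ge-1$, and we set $\mu=(E+2)^{1/2}\ge1$ and $\E=|v'|^2+\mu^2|v|^2$.

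Consider first a critical interval $I$ of length $h$, and let $I'$ be the subinterval appearing in the definition. Every solution of $v_0''+Ev_0=0$ satisfies
$$\sup_I\left(|v_0|^2+\frac{|v_0'|^2}{\mu^2+h^{-2}}\right)\lesssim\frac1h\int_{I'}|v_0|^2\,\dd x.$$
Indeed, after rescaling $I$ to unit length this follows from compactness when $Eh^2$ is bounded, and from the approximate orthogonality of the two exponential solutions on $I'$ when $Eh^2$ is large. Let $v_0$ have the same Cauchy data as $v$ at an endpoint of $I$. By Duhamel's formula, $|v-v_0|+h|v'-v_0'|\lesssim h\int_I|F|\,\dd x$ on $I$. Since $I$ is critical, we have $\int_{I'}|v|^2\,\dd x\lesssim h^2\Theta$ and $(\int_I|F|\,\dd x)^2\lesssim h\|f\|^2+h\inv\Theta$. Therefore
\begin{equation}\label{eq:crit}
\sup_I\left(|v|^2+\frac{|v'|^2}{\mu^2+h^{-2}}\right)\lesssim h\Theta+h^3\|f\|^2.
\end{equation}
This proves the required bound at all points of critical intervals. Any other point lies in an interval $J$ of length at most $p$ on which $V\le\ell^{-2}$ and which, by \eqref{eq:crit} with $h=\ell$, contains a point $x_0$ such that
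\begin{equation}\label{eq:start}
\E(x_0)\lesssim\mu^2\big(\ell\inv\Theta+\|f\|^2\big).
\end{equation}
Let $X=\int_J|F||v'|\,\dd x$ and $Y=X+\sup_J\E$. We have $\E'=2\R(\overline{v'}(F+2v))$, so that $|\E'|\le2|F||v'|+2\E$. By Gronwall's inequality,
\begin{equation}\label{eq:gron}
Y\lesssim\E(x_0)+X.
\end{equation}

In order to estimate $X$ we show that
\begin{equation}\label{eq:sub}
\int_{J\cap\{|v|\le\delta|v'|\}}|v'|^2\,\dd x\lesssim\delta\mu Y,\quad\delta>0.
\end{equation}
For $(z_1,z_2)\in\CC^2\setminus\{0\}$ let
$$N=\big(|z_1|^2+\delta^2|z_2|^2\big)^{1/2},\qquad\Phi(z_1,z_2)=N\inv|z_2|\R(\overline{z_1}z_2),$$
and let $\Phi(0,0)=0$. Then $\Phi$ is continuously differentiable in the real sense, $|\Phi|\le|z_2|^2$, and the derivative of $\Phi$ with respect to $z_2$ has norm at most $3|z_1||z_2|/N\le3|z_2|$. Its derivative with respect to $z_1$ in the direction $z_2$ is
$$\frac{|z_2|^3}{N}-\frac{|z_2|(\R(\overline{z_1}z_2))^2}{N^3}\ge\frac{\delta^2|z_2|^5}{N^3}.$$
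The right-hand side is always non-negative, and it is at least $|z_2|^2/(3\delta)$ if $|z_1|\le\delta|z_2|$. Integrating the derivative of $\Phi(v,v')$ over $J$, we find that the left-hand side of \eqref{eq:sub} is at most
$$6\delta\sup_J|v'|^2+9\delta\int_J|v'||v''|\,\dd x.$$
Since $|E|\le\mu^2$, we have $|v'||v''|\le|F||v'|+\mu\E$, and \eqref{eq:sub} follows.

If $B>0$, we split $J$ according to whether or not $|v|\le\delta|v'|$, where $\delta=K^{1/4}B^{-1/2}$. By \eqref{eq:sub},
$$\int_JV_2|v'|^2\,\dd x\lesssim\delta^{-2}K\Theta+B\delta\mu Y\le\Lambda^2\Theta+\mu\Lambda Y.$$
The final bound is trivial if $B=0$. It also holds with $\min\{V_1,\ell^{-2}\}$ in place of $V_2$, by the same argument with $\delta=\ell$. Moreover, $\int_JV_3|v'|^2\,\dd x\lesssim KY$. Since $V\le\min\{V_1,\ell^{-2}\}+V_2+V_3$ on $J$, the Cauchy-Schwarz inequality gives
$$X\lesssim\|f\|Y^{1/2}+\Lambda\Theta+(\mu\Lambda\Theta Y)^{1/2}.$$
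Together with \eqref{eq:start} and \eqref{eq:gron} this shows that $Y\lesssim\mu^2(\|f\|^2+\Lambda\Theta)$. As $|v|^2\le\mu^{-2}Y$ on $J$, we obtain \eqref{eq:ode}.
\end{proof}

Regularity beyond $C^2$ will be used only through the next lemma.

\begin{lem}\label{lem:adm}
Let $\beta>0$ and let $W\in C^\beta(\RR)$ be non-negative, $p$-periodic and not identically zero. Then there exist $c,c_1\in(0,1)$ with the following property. If $\lambda$ is sufficiently large and $\ell=c_1\lambda^{-1/(\beta+2)}$, then $(\lambda W,V_1)$ is $\ell$-admissible for every bounded $p$-periodic $V_1\ge0$ such that $V_1\ge\lambda W-\ell^{-2}/4$.
\end{lem}

\begin{proof}
Let $V=\lambda W$ and $G(x,h)=h^2\max_{[x,x+h]}V$. We claim that $[x,x+h]$ is critical whenever $h\le\ell$ and $G(x,h)=1$. On this interval $V$ differs from its Taylor polynomial $q$ by at most $C\lambda h^\beta\le Cc_1^{\beta+2}h^{-2}$, and we choose $c_1$ so that this is at most $h^{-2}/10$. Then $|q|\le2h^{-2}$ on the interval, and hence $|q'|\lesssim h^{-3}$ there, because the degree of $q$ is less than $\beta$. It follows that $V\ge h^{-2}/2$, and so $V_1\ge h^{-2}/4$, on a subinterval of length $ch$ containing a point at which $V$ attains its maximum. This proves the claim.

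The set $Z=\{x:G(x,\ell)\ge1\}$ is closed and periodic, and it is non-empty for large $\lambda$ since $\lambda\ell^2\to\infty$. If $x\in Z$, then $G(x,h)=1$ for some $h\le\ell$ by continuity, so $x$ lies in a critical interval. If $x\notin Z$, let $x_0$ be the first point of $Z$ to the right of $x$. Then $G(x_0,\ell)=1$ and $V\le\ell^{-2}$ on $[x,x_0]$.
\end{proof}

We now turn to the torus. Let $\Gamma^*$ be the lattice of all $k\in\RR^2$ for which $e_k(z)=e^{ik\cdot z}$ is a function on $\TT$. Given a primitive vector $j\in\Gamma^*$, we use the positively oriented orthonormal coordinates $(x,y)$ in which $j=(|j|,0)$, and we write $k=(k_x,k_y)$ accordingly. The lines on which $x$ is constant are closed geodesics, and every closed geodesic arises in this way. The mean of a function $g$ over these geodesics is a function of $x$ with period $p_j=2\pi/|j|$, which we denote by $\av g$. The numbers $k_y$, $k\in\Gamma^*$, form a group $d_j\ZZ$ with $d_j>0$. For large $\lambda$, let $n_j$ be the element of $d_j\ZZ$ nearest to $\lambda$ (the smaller one if there are two), and let $E_j=\lambda^2-n_j^2$. Let $\Pi_j$ be the orthogonal projection onto the closed span of $\{e_k:k_y=n_j\}$. Then
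$$\Pi_ju=e^{in_jy}v_j(x),\qquad v_j=\av{e^{-in_jy}u},$$
and $v_j(\cdot+p_j)=\zeta v_j$ for a constant $\zeta$ of modulus one. If $P_\lambda u=f$, then $-v_j''-E_jv_j=\av{e^{-in_jy}(f-i\lambda bu)}$, so by the Cauchy-Schwarz inequality
\begin{equation}\label{eq:ineq}
|v_j''+E_jv_j|\le|\Pi_jf|+(\lambda\av b)^{1/2}(\lambda\av{b|u|^2})^{1/2}.
\end{equation}

Given a damping $b$, fix a closed disc $\omega$ such that $b$ is bounded away from zero on a neighbourhood of $\omega$. By uniform approximation of a continuous function supported in $\omega$, we find a real trigonometric polynomial $\psi$ such that
\begin{equation}\label{eq:psi}
\int\psi=1\quad\text{and}\quad\psi\le C\one_\omega+\tfrac12.
\end{equation}
Let $\J=-\J$ be the finite set of primitive vectors which are parallel to a non-zero frequency of $\psi$. If $j\notin\J$, then $\av\psi=1$. Hence every closed geodesic which misses $\omega$ corresponds to some $j\in\J$. We set $\xi=\frac14(\lambda\min_{j\in\J}d_j)^{1/2}$ and
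$$\J_\lambda=\{j\in\J:E_j\le\xi^2/2\}.$$

For $\rho>0$ let $b_\rho(z)=\inf_{|h|<\rho}b(z+h)$; this function is upper semicontinuous. We shall measure the regularity of $b$ by the condition
\begin{equation}\label{eq:alpha}
b\le2b_\rho+C\rho^\alpha,\quad0<\rho\le1.
\end{equation}
It always holds with $\alpha=0$, and if $b\in C^\beta(\TT)$ it holds with $\alpha=\min\{\beta,2\}$. This is clear for $\beta\le1$. For $\beta>1$, Taylor's formula and the inequalities $b(z\pm h)\ge0$ give $|\nabla b(z)\cdot h|\le b(z)+C|h|^\alpha$, and hence $b(z+h)\le2b(z)+2C|h|^\alpha$.

The following theorem shows that $u$ is close to the sum of the modes $\Pi_ju$, $j\in\J_\lambda$, and that these modes are damped individually.

\begin{thm}\label{thm:red}
Let $b$ be a damping which satisfies \eqref{eq:alpha} for some $\alpha\in[0,2]$, and let $\ep\in(0,1/2)$. Suppose that $\lambda$ is sufficiently large, $u\in H^2(\TT)$ and $P_\lambda u=f$, and set
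\begin{equation}\label{eq:Theta}
r=\lambda^{-1/2+\ep},\qquad\Theta=\|f\|\|u\|+\lambda^{-1/2}\|f\|^2+\lambda\inv\|u\|^2.
\end{equation}
Then $\lambda\int b|u|^2\le\Theta$ and
\begin{equation}\label{eq:red1}
\Big\|u-\sum_{j\in\J_\lambda}\Pi_ju\Big\|^2\lesssim(\lambda^{-1/2}+r^\alpha)\Theta.
\end{equation}
Furthermore, there is a function $b^*$ such that
\begin{equation}\label{eq:layers}
0\le b^*\lesssim r^\alpha,\qquad b\le4b_r+2b^*+Cr^{2\alpha},
\end{equation}
and for every $j\in\J_\lambda$ we have
\begin{equation}\label{eq:red2}
\lambda\int b_r|\Pi_ju|^2\lesssim\Theta,\qquad\lambda\int b^*|\Pi_ju|^2\lesssim(1+\lambda r^{2\alpha})\Theta.
\end{equation}
\end{thm}

\begin{proof}
The first assertion holds because $\lambda\int b|u|^2=\I(f,u)$. Let $L=-\Delta-\lambda^2$ and $F=Lu=f-i\lambda bu$, so that $\|F\|^2\lesssim\lambda\Theta$. We write $m(D)$ for the Fourier multiplier with symbol $m$. Two observations about such operators will be used repeatedly. First, let
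$$S=\big\{k\in\Gamma^*:\big||k|^2-\lambda^2\big|<\xi^2/4\big\}.$$
If $|m|\lesssim1$ and $m$ vanishes on $S$, then by Parseval's identity
\begin{equation}\label{eq:ell}
\|m(D)u\|^2\lesssim\lambda^{-2}\|F\|^2\lesssim\lambda\inv\Theta.
\end{equation}
Secondly, let us say that $m$ is \emph{local at scale $\rho$} if it is the Fourier transform of a measure $\nu$ on $\RR^2$ such that $\int_{\RR^2}(1+|h|/\rho)^N\,\dd|\nu|(h)$ is bounded uniformly in $\lambda$ for each $N$. This property is preserved under products and under translations of the symbol. If it holds, then
\begin{equation}\label{eq:loc}
\lambda\int b_{\rho\lambda^\ep}|m(D)u|^2\lesssim\Theta.
\end{equation}
Indeed, the norm of $b_{\rho\lambda^\ep}^{1/2}u(\cdot-h)$ is at most $\|b^{1/2}u\|$ for $|h|<\rho\lambda^\ep$. It is at most $C\|u\|$ for the remaining $h$, and these form a set of $|\nu|$-measure $O(\lambda\inv)$. Thus \eqref{eq:loc} follows from Minkowski's inequality.

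We next describe the set $S$. Let $j\in\J$ and $k\in S$. If $k_y\ne\pm n_j$, then $|k_y^2-\lambda^2|\ge d_j\lambda/2\ge8\xi^2$, and therefore
\begin{equation}\label{eq:gap}
|k_x|\ge2\xi\quad\text{if $k\in S$ and $k_y\ne\pm n_j$.}
\end{equation}
If $k_y=\pm n_j$, then $|k_x^2-E_j|<\xi^2/4$. In this case $|k_x|<\xi$ if $j\in\J_\lambda$, and $|k_x|>\xi/2$ otherwise. Let $\xi_j=\xi$ for $j\in\J_\lambda$ and $\xi_j=\xi/4$ for $j\in\J\setminus\J_\lambda$. Choose a smooth function $\varphi\colon\RR\to[0,1]$ which is supported in $(-2,2)$ and equals $1$ on $[-1,1]$. In the coordinates associated with $j$ we define
$$\varphi_j(k)=\varphi\left(\frac{k_x}{\xi_j}\right),\qquad\chi_j(k)=\varphi\left(\frac{|k-(0,\lambda)|}{\kappa\lambda}\right),$$
where $\kappa>0$ is so small that the functions $\chi_j$, $j\in\J$, have disjoint supports. Then $\varphi_j$ is local at scale $\lambda^{-1/2}$ and $\chi_j$ is local at scale $\lambda\inv$. Let $m_0=\prod_{j\in\J}(1-\varphi_j)$ and $w=m_0(D)u$. By the above description, on $S$ the function $m_0$ agrees with the symbol of $I-\sum_{j\in\J_\lambda}\Pi_j$. For $j\in\J_\lambda$, both $\chi_j\varphi_j$ and $\chi_j(1-m_0)$ agree on $S$ with the symbol of $\Pi_j$.

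By \eqref{eq:ell}, it suffices to prove \eqref{eq:red1} with $\|w\|^2$ on the left-hand side. Since $b_r\gtrsim1$ on $\omega$, it follows from \eqref{eq:psi} and \eqref{eq:loc} that
\begin{equation}\label{eq:w}
\|w\|^2\lesssim\lambda\inv\Theta+\sum_l|(e_lw,w)|,
\end{equation}
where $l$ runs over the non-zero frequencies of $\psi$. Each such $l$ is a positive multiple of some $j\in\J$. Let $m_l(k)=m_0(k)/(2l\cdot k+|l|^2)$. The function
$$s\mapsto\frac{1-\varphi(s)}{2|l|s+|l|^2/\xi_j}$$
is bounded in every Sobolev space $H^N(\RR)$, uniformly for large $\lambda$. Hence $\lambda^{1/2}m_l$ is local at scale $\lambda^{-1/2}$, and $\lambda^{1/2}|m_l|\lesssim m_0$. The identity $Le_l-e_lL=e_l(2l\cdot D+|l|^2)$ gives
$$(e_lw,w)=\big(e_l\,m_0(D+l)m_l(D)u,F\big)-\big(F,e_{-l}\,m_l(D-l)m_0(D)u\big).$$
In both terms $F$ is paired with a function of modulus $\lambda^{-1/2}|m(D)u|$, where $m$ is local at scale $\lambda^{-1/2}$ and $|m|\lesssim m_0$. For such a symbol, \eqref{eq:alpha} and \eqref{eq:loc} show that $\lambda\int b|m(D)u|^2\lesssim\Theta+\lambda r^\alpha\|w\|^2$. Since $F=f-i\lambda bu$, we obtain
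$$|(e_lw,w)|\lesssim\lambda^{-1/2}\big(\|f\|\|w\|+\Theta+(\lambda r^\alpha\Theta)^{1/2}\|w\|\big).$$
We insert this into \eqref{eq:w} and use $\|f\|^2\le\lambda^{1/2}\Theta$. The result is $\|w\|^2\lesssim(\lambda^{-1/2}+r^\alpha)\Theta$, which proves \eqref{eq:red1}.

Now let $j\in\J_\lambda$. By \eqref{eq:ell} we have $\|\Pi_ju-(\chi_j\varphi_j)(D)u\|^2\lesssim\lambda\inv\Theta$, so the first estimate in \eqref{eq:red2} follows from \eqref{eq:loc}. Let $b^*=\min\{b_{r^2},Cr^\alpha\}$, with $C$ as in \eqref{eq:alpha}. Then $b_{r^2}\le2b_r+b^*$ and $b\le2b_{r^2}+Cr^{2\alpha}$, which gives \eqref{eq:layers}. Since $r^2\ge\lambda^{-1+\ep}$, the estimate \eqref{eq:loc} shows that $\lambda\int b^*|\chi_j(D)u|^2\lesssim\Theta$. Moreover, $\|\Pi_ju-\chi_j(D)u\|^2\lesssim\|w\|^2+\lambda\inv\Theta$ by \eqref{eq:ell}. Hence
$$\lambda\int b^*|\Pi_ju|^2\lesssim\Theta+\lambda r^\alpha(\lambda^{-1/2}+r^\alpha)\Theta\lesssim(1+\lambda r^{2\alpha})\Theta,$$
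which is the second estimate in \eqref{eq:red2}.
\end{proof}

For lower bounds we need a standard inequality; compare \cite{CPSST23}. Suppose that $Q=H+iV$ is invertible, where $H$ is self-adjoint and $V$ is bounded and non-negative. Then $\|V^{1/2}(Q^*)\inv f\|^2=|\I(f,(Q^*)\inv f)|$ for every $f$, and taking adjoints we find that
\begin{equation}\label{eq:diss}
\|Q\inv V^{1/2}\|^2\le\|Q\inv\|.
\end{equation}
This allows us to use rather crude approximate solutions.

\begin{lem}\label{lem:lower}
Let $b$ be a damping, let $j\in\Gamma^*$ be primitive, and let $\beta>0$ and $0\le\tau\le\min\{\beta,1\}$. Suppose that $\av b(x)\lesssim\dist(x,I)^\beta$, $x\in\RR$, for some compact interval $I$ of positive length. Suppose further that for all small $\ell>0$ each of the two strips on which $\ell\le\dist(x,I)\le2\ell$ contains a rectangle, of width $\ell$ in $x$ and of length $\gtrsim\ell^\tau$ in $y$, on which $b\gtrsim\ell^{\beta-\tau}$. Then $M_b(s)\gtrsim s^{(\beta+3)/(\beta+2)}$ for large $s$.
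\end{lem}

\begin{proof}
Let $I=[x_-,x_+]$. Since $\av b$ vanishes on $I$, we have $x_+-x_-<p_j$ and $j\in\J$. For large $n\in d_j\ZZ$ let
$$\ell=n^{-1/(\beta+2)},\qquad\eta=\frac{\pi}{x_+-x_-+4\ell},\qquad\lambda=(n^2+\eta^2)^{1/2},$$
so that $n_j=n$. Choose a smooth function $\theta$ which equals $1$ on $[x_--\ell,x_++\ell]$, is supported in $(x_--2\ell,x_++2\ell)$ and satisfies $|\theta^{(N)}|\lesssim\ell^{-N}$ for each $N\ge0$. Let $v(x)=\theta(x)\sin(\eta(x-x_-+2\ell))$. Then $u_0=v(x)e^{iny}$ defines a function on $\TT$ which is supported in an embedded cylinder. Since $|v|\lesssim\ell$ outside $I$, we have
$$\|u_0\|\asymp1,\qquad\lambda\int b|u_0|^2\lesssim\lambda\ell^{\beta+3}\lesssim\ell.$$
Let $L$ and $S$ be as in the proof of Theorem~\ref{thm:red}. Then $Lu_0=(h_-(x)+h_+(x))e^{iny}$, where $h_\pm$ are supported in the two strips and $|h_\pm^{(N)}|\lesssim\ell^{-1-N}$. Choose smooth functions $\rho_\pm(y)$ of mean one on the closed geodesics, supported in the $y$-ranges of the two rectangles and such that $|\rho_\pm^{(N)}|\lesssim\ell^{-\tau(1+N)}$. Let
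$$F=\big(h_-(x)\rho_-(y)+h_+(x)\rho_+(y)\big)e^{iny}.$$
Then $\Pi_jF=Lu_0$ and $\|F\|^2\lesssim\ell^{-1-\tau}$. By the lower bound for $b$ we may write $F=(\lambda b)^{1/2}g$, where $\|g\|^2\lesssim\lambda\inv\ell^{-1-\beta}\lesssim\ell$.

Write $F-\Pi_jF=F_1+F_2$, where $F_1$ has frequencies outside $S$ and $F_2$ has frequencies in $S$. By \eqref{eq:gap}, the frequencies of $F_2$ are at distance $\gtrsim\lambda^{1/2}$ from $(0,n)$. The derivatives of order $N$ of $e^{-iny}F$ are $O(\ell^{-2-N})$, and $\lambda^{1/2}\ell$ grows like a positive power of $\lambda$. Hence $\|F_2\|\lesssim\ell$. Next, there is a solution of $Lu_1=F_1$ with $\|u_1\|\lesssim\lambda\inv\|F\|$, so that $\lambda\|u_1\|^2\lesssim\ell^{\beta+1-\tau}\le\ell$. The function $u=u_0+u_1$ therefore satisfies $\|u\|\asymp1$ and $\lambda\int b|u|^2\lesssim\ell$, and
$$P_\lambda u=(\lambda b)^{1/2}\big(g+i(\lambda b)^{1/2}u\big)-F_2.$$
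By \eqref{eq:diss} we obtain $1\lesssim(\ell\|P_\lambda\inv\|)^{1/2}+\ell\|P_\lambda\inv\|$. Thus $\|P_\lambda\inv\|\gtrsim\lambda^{1/(\beta+2)}$ along a sequence of values of $\lambda$ with bounded gaps, and the result follows from \eqref{eq:RP}.
\end{proof}

\section{Optimal decay for damped waves}\label{sec:main}

We are now in a position to prove our main result. The lower bound in part (b) is due to Kleinhenz \cite{Kl19}; we include it because it is immediate from Lemma~\ref{lem:lower}.

\begin{thm}\label{thm:main}
Let $\TT$ be a flat two-dimensional torus and let $\beta>0$.
\begin{enumerate}
\item[\textup{(a)}] If $\beta\ge4/5$, then for every non-negative $b\in C^\beta(\TT)$ which is not identically zero we have
$$\|T(t)A\inv\|=O\big(t^{-(\beta+2)/(\beta+3)}\big),\quad t\to\infty.$$
\item[\textup{(b)}] There exists a damping $b\in C^\beta(\TT)$ such that $\|T(t)A\inv\|\gtrsim t^{-(\beta+2)/(\beta+3)}$ for large $t$.
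\item[\textup{(c)}] If $\beta<4/5$, then for every damping $b\in C^\beta(\TT)$ we have $\|T(t)A\inv\|=O(t^{-\sigma})$ as $t\to\infty$ whenever
$$\sigma<\min\left\{\frac{\beta+2}{\beta+3},\ \frac1{2-\beta},\ \frac4{7-2\beta}\right\}.$$
This minimum is greater than $1/2$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $b\in C^\beta(\TT)$ be a damping and let $\alpha=\min\{\beta,2\}$. We apply Theorem~\ref{thm:red} with a small $\ep>0$. For $j\in\J_\lambda$ let
$$V=\lambda\av b,\quad V_1=4\lambda\av{b_r},\quad V_2=2\lambda\av{b^*},\quad V_3=C\lambda r^{2\alpha},$$
so that $V\le V_1+V_2+V_3$ by \eqref{eq:layers}. Let $\ell\asymp\lambda^{-1/(\beta+2)}$ be given by Lemma~\ref{lem:adm} for $W=\av b$. We have $1-\alpha/2<2/(\beta+2)$, so for small $\ep$
\begin{equation}\label{eq:small}
V_2+V_3\lesssim\lambda r^\alpha=o(\ell^{-2}),\quad\lambda\to\infty.
\end{equation}
Hence $(V,V_1)$ is $\ell$-admissible for large $\lambda$. By \eqref{eq:ineq} and \eqref{eq:red2} we may apply Lemma~\ref{lem:ode} to $v_j$, with a constant multiple of $\Theta$ and with $B\asymp\lambda r^\alpha$ and $K\asymp1+\lambda r^{2\alpha}$. Combining the result with \eqref{eq:red1}, we obtain
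\begin{equation}\label{eq:final}
\|u\|^2\lesssim\|f\|^2+\Lambda\big(\|f\|\|u\|+\lambda^{-1/2}\|f\|^2+\lambda\inv\|u\|^2\big),
\end{equation}
where $\Lambda\asymp\lambda^{1/(\beta+2)}+K+B^{1/2}K^{1/4}$. Provided that $\Lambda=o(\lambda)$, this implies that $\|P_\lambda\inv\|\lesssim\Lambda$ for large $\lambda$.

If $\beta>1$ and $\ep$ is small, then $K\asymp1$, and $\Lambda\asymp\lambda^{1/(\beta+2)}$ by \eqref{eq:small}. If $\beta\le1$, then
$$\Lambda\lesssim\lambda^{1/(\beta+2)}+\lambda^{1-\beta+2\ep}+\lambda^{3/4-\beta/2+\ep},$$
which is $o(\lambda)$ for small $\ep$. For $4/5\le\beta\le1$ we have $1-\beta\le3/4-\beta/2<1/(\beta+2)$, so the first term dominates. Thus
\begin{equation}\label{eq:res}
\|P_\lambda\inv\|\lesssim\lambda^{1/(\beta+2)}\quad\text{for $\beta\ge4/5$ and large $\lambda$.}
\end{equation}
Parts (a) and (c) now follow from \eqref{eq:RP} and Theorem~\ref{thm:BT}.

For (b), fix a primitive vector $j$ and a number $a\in(0,p_j/2)$. Let $b$ be the $p_j$-periodic function of $x$ which equals $(a^2-x^2)_+^\beta$ for $|x|\le p_j/2$. Then $b\in C^\beta(\TT)$, and Lemma~\ref{lem:lower} applies with $I=[a,p_j-a]$ and $\tau=0$. Theorem~\ref{thm:BT} gives the result.
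\end{proof}

Theorem~\ref{thm:red} holds for all dampings when $\alpha=0$, so the same argument applies to discontinuous dampings as long as $b_r$ is comparable to $b$ on most of the torus.

\begin{thm}\label{thm:disc}
Let $\Omega\subset\TT$ be a non-empty open set, and let $b$ be a damping which vanishes outside $\Omega$.
\begin{enumerate}
\item[\textup{(a)}] Suppose that $b\asymp1$ on $\Omega$ and that the $\rho$-neighbourhood of $\partial\Omega$ has area $O(\rho)$ as $\rho\to0$. Then $\|T(t)A\inv\|=O(t^{-\sigma})$ as $t\to\infty$ for every $\sigma<2/3$.
\item[\textup{(b)}] Suppose that $\overline\Omega$ is an embedded Euclidean disc with interior $\Omega$, and that $b\asymp\dist(\cdot,\partial\Omega)^\gamma$ on $\Omega$ for some $\gamma\ge0$. Then
$$\|T(t)A\inv\|\lesssim t^{-(2\gamma+5)/(2\gamma+7)}$$
for large $t$. The reverse inequality also holds if some closed geodesic misses $\overline\Omega$.
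\end{enumerate}
\end{thm}

\begin{proof}
We use Theorem~\ref{thm:red} with $\alpha=0$ and a small $\ep>0$, and Lemma~\ref{lem:ode} with $V_2=0$ and $B=0$. Let $j\in\J_\lambda$.

In case (a) we have $b\le C(b_r+\one_N)$, where $N$ is the $r$-neighbourhood of $\partial\Omega$. Let $V=\lambda\av b$, $V_1=C\lambda\av{b_r}$, $V_3=C\lambda\av{\one_N}$ and $\ell=(\lambda\sup b)^{-1/2}$. Then $V\le\ell^{-2}$ everywhere and $V_1\gtrsim\ell^{-2}$ on a fixed interval, so $(V,V_1)$ is $\ell$-admissible for large $\lambda$. Since $\int V_3\lesssim\lambda r$, we obtain \eqref{eq:final} with $\Lambda\asymp\lambda^{1/2+\ep}$. This proves (a).

In case (b) let $\beta=\gamma+1/2$. We may assume that $\Omega$ is the image of the planar disc of radius $a$ centred at the origin. For $|x|<a$ let $\delta=a-|x|$. The chord of this disc with first coordinate $x$ has length $\lesssim\delta^{1/2}$, and all its points lie within distance $\delta$ of the boundary. Its points with $y^2\le a\delta/2$ are at distance at least $\delta/4$ from the boundary, so $b_r\gtrsim\delta^\gamma$ at these points if $\delta\ge8r$. Consequently, the function
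$$W(x)=\sum_{m\in\ZZ}\big(a^2-(x+mp_j)^2\big)_+^\beta,$$
which belongs to $C^\beta(\RR)$, satisfies
$$\av b\lesssim W\lesssim\av{b_r}+r^\beta\one_N,$$
where $N$ now denotes the $8r$-neighbourhood of $\{\pm a\}+p_j\ZZ$. We let $V$, $V_1$ and $V_3$ be constant multiples of $\lambda W$, $\lambda\av{b_r}$ and $\lambda r^\beta\one_N$ such that $\lambda\av b\le V\le V_1+V_3$. With $\ell\asymp\lambda^{-1/(\beta+2)}$ as in Lemma~\ref{lem:adm}, we have $r=o(\ell)$ and hence $\sup V_3=o(\ell^{-2})$. So $(V,V_1)$ is $\ell$-admissible for large $\lambda$. Moreover, $\int V_3\lesssim\lambda r^{\beta+1}\lesssim\ell\inv$ for small $\ep$, because $(1-\beta)/2<1/(\beta+2)$ when $\beta\ge1/2$. Thus \eqref{eq:final} holds with $\Lambda\asymp\lambda^{1/(\beta+2)}$, and the upper bound follows.

If a closed geodesic misses $\overline\Omega$, then $2a<p_j$ for the corresponding primitive vector $j$. By the above description of the chords, the hypotheses of Lemma~\ref{lem:lower} are satisfied with $I=[a,p_j-a]$ and $\tau=1/2$. The lower bound now follows from Theorem~\ref{thm:BT}.
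\end{proof}

Our last result compares a damping with its averages $\av b$, which we regard as dampings on $\TT$ depending on one coordinate. It does not assume that $M_b$ behaves like a power.

\begin{thm}\label{thm:av}
Let $b\in C^2(\TT)$ be a damping, and let $\J$ be the finite set defined in Section~\ref{sec:prelim}. Then
$$M_b(s)\asymp\max_{j\in\J}M_{\av b}(s),\quad s\ge0.$$
\end{thm}

\begin{proof}
Let $Q_j$ be the operator $\Pi_jP_\lambda\Pi_j$ on the range of $\Pi_j$. We identify it with $-\partial_x^2-E_j+iV$, where $V=\lambda\av b$, acting on quasi-periodic functions. Lemmas~\ref{lem:ode} and~\ref{lem:adm}, with $V_1=V$ and $V_2=V_3=0$, give $\|v\|^2\lesssim\|Q_jv\|^2+\lambda^{1/4}\|Q_jv\|\|v\|$ for large $\lambda$. Since $Q_j$ has compact resolvent, it is therefore invertible, and $\|Q_j\inv\|\lesssim\lambda^{1/4}$. Let
$$N_b=\lambda^{-1/2}+\|P_\lambda\inv\|,\qquad q=\lambda^{-1/2}+\max_{j\in\J_\lambda}\|Q_j\inv\|,$$
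where an empty maximum is zero. Then $q\lesssim\lambda^{1/4}$, and $N_b\lesssim\lambda^{1/4}$ by \eqref{eq:res}. We claim that $N_b\asymp q$ for large $\lambda$.

Let $P_\lambda u=f$. We apply Theorem~\ref{thm:red} with $\alpha=2$ and $\ep=1/8$, so that $\lambda r^{2\alpha}=\lambda^{-1/2}$. Let
$$\Theta'=\|f\|\|u\|+\lambda^{-1/2}\big(\|f\|^2+\|u\|^2\big).$$
For $j\in\J_\lambda$ it follows from \eqref{eq:layers} and \eqref{eq:red2} that $\lambda\int b|\Pi_ju|^2\lesssim\Theta'$, and hence $\lambda\int b|u-\Pi_ju|^2\lesssim\Theta'$. Now
$$Q_j\Pi_ju=\Pi_jf-i\lambda\Pi_j\big(b(u-\Pi_ju)\big).$$
By the Cauchy-Schwarz inequality on each geodesic, the last term has the form $V^{1/2}g$, where $g$ lies in the range of $\Pi_j$ and $\|g\|^2\lesssim\Theta'$. So \eqref{eq:diss} gives
\begin{equation}\label{eq:compare}
\|\Pi_ju-Q_j\inv\Pi_jf\|^2\lesssim\|Q_j\inv\|\,\Theta',\quad j\in\J_\lambda.
\end{equation}
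From \eqref{eq:red1} and \eqref{eq:compare} we obtain $\|u\|^2\lesssim q^2\|f\|^2+q\Theta'$. Since $\lambda^{-1/2}\le q\lesssim\lambda^{1/4}$, this implies that $\|u\|\lesssim q\|f\|$, so $N_b\lesssim q$. Conversely, given $j\in\J_\lambda$, choose a unit vector $f$ in the range of $\Pi_j$ with $\|Q_j\inv f\|\ge\|Q_j\inv\|/2$, and let $u=P_\lambda\inv f$. Then $\|u\|\le N_b$ and $\Theta'\lesssim N_b$. By \eqref{eq:compare} we have $\|Q_j\inv\|^2\lesssim N_b^2+\|Q_j\inv\|N_b$. Hence $q\lesssim N_b$, which proves the claim.

Each average $\av b$ lies in $C^2(\TT)$ and is bounded away from zero on a neighbourhood of $\omega$. So the claim also applies to the damping $\av b$, with the same sets $\J$ and $\J_\lambda$. The operators $Q_{\pm j}$ are the same for this damping as for $b$. Its averages in all other directions are equal to a positive constant, so the inverses of the remaining operators have norm $O(\lambda\inv)$. Therefore $N_b\asymp\max_{j\in\J}N_{\av b}$ for large $\lambda$, and by \eqref{eq:RP}
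\begin{equation}\label{eq:Mav}
s^{1/2}+M_b(s)\asymp s^{1/2}+\max_{j\in\J}M_{\av b}(s),\quad s\ge0.
\end{equation}

It remains to remove the term $s^{1/2}$. If every geodesic meets $\{b>0\}$, then all the averages $\av b$ are strictly positive. In this case all the functions in the statement are bounded \cite{RT74}, and there is nothing to prove. Otherwise some geodesic misses $\{b>0\}$. It is not dense, so it is closed, and it is given by $x=x_0$ for some $j\in\J$. Both $b$ and $\av b$ are then $O((x-x_0)^2)$. Let $\varphi$ be the cut-off function from the proof of Theorem~\ref{thm:red}. For large $\lambda\in d_j\ZZ$, the function $u=\varphi(\lambda^{1/4}(x-x_0))e^{i\lambda y}$ satisfies $\|P_\lambda u\|\lesssim\lambda^{1/2}\|u\|$ for either of these two dampings. By \eqref{eq:RP}, both $M_b(s)$ and $M_{\av b}(s)$ are $\gtrsim s^{1/2}$, and the result follows from \eqref{eq:Mav}.
\end{proof}

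\begin{rem}
By Theorems~\ref{thm:main} and~\ref{thm:av}, a damping $b\in C^2(\TT)$ gives the rate $t^{-(\beta+2)/(\beta+3)}$ as soon as its finitely many averages $\av b$, $j\in\J$, are of class $C^\beta$, even if $b$ itself is not. Moreover, whenever $M_b$ has positive increase we have $\|T(t)A\inv\|\asymp M_b\inv(t)\inv$ by \cite{RSS19}, so in that case the averages determine the exact rate of decay. Some questions remain open. The exponent $2/3$ in Theorem~\ref{thm:disc}(a) cannot be increased, as the case of a strip shows, but we do not know whether $\sigma=2/3$ is allowed. We do not claim that the threshold $4/5$ or the exponents in Theorem~\ref{thm:main}(c) are optimal, and we obtain no improvement for arbitrary bounded dampings. Finally, the gap \eqref{eq:gap} is special to two dimensions, and our results do not cover tori of higher dimension.
\end{rem}

\begin{thebibliography}{99}

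\bibitem{AL14} N.~Anantharaman and M.~L\'eautaud, \emph{Sharp polynomial decay rates for the damped wave equation on the torus}, with an appendix by S.~Nonnenmacher, Anal. PDE \textbf{7} (2014), 159--214.

\bibitem{BD08} C.J.K.~Batty and T.~Duyckaerts, \emph{Non-uniform stability for bounded semi-groups on Banach spaces}, J. Evol. Equ. \textbf{8} (2008), 765--780.

\bibitem{BT10} A.~Borichev and Y.~Tomilov, \emph{Optimal polynomial decay of functions and operator semigroups}, Math. Ann. \textbf{347} (2010), 455--478.

\bibitem{BH07} N.~Burq and M.~Hitrik, \emph{Energy decay for damped wave equations on partially rectangular domains}, Math. Res. Lett. \textbf{14} (2007), 35--47.

\bibitem{CPSST23} R.~Chill, L.~Paunonen, D.~Seifert, R.~Stahn and Y.~Tomilov, \emph{Nonuniform stability of damped contraction semigroups}, Anal. PDE \textbf{16} (2023), 1089--1132.

\bibitem{CST20} R.~Chill, D.~Seifert and Y.~Tomilov, \emph{Semi-uniform stability of operator semigroups and energy decay of damped waves}, Philos. Trans. Roy. Soc. A \textbf{378} (2020); arXiv:2007.04711.

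\bibitem{DK20} K.~Datchev and P.~Kleinhenz, \emph{Sharp polynomial decay rates for the damped wave equation with H\"older-like damping}, Proc. Amer. Math. Soc. \textbf{148} (2020), 3417--3425.

\bibitem{DKP25} K.~Datchev, P.~Kleinhenz and A.~Prouff, \emph{Geometry of wave damping on the torus}, preprint, 2025.

\bibitem{DS19} G.~Debruyne and D.~Seifert, \emph{Optimality of the quantified Ingham-Karamata theorem for operator semigroups with general resolvent growth}, Arch. Math. \textbf{113} (2019); arXiv:1812.10978.

\bibitem{De26} Z.~Deng, \emph{Endpoint exclusion for bounded damping on the standard flat two-torus}, preprint, 2026; arXiv:2611.26631.

\bibitem{Fe83} C.~Fefferman, \emph{The uncertainty principle}, Bull. Amer. Math. Soc. \textbf{9} (1983), 129--206.

\bibitem{Ja90} S.~Jaffard, \emph{Contr\^ole interne exact des vibrations d'une plaque rectangulaire}, Portugal. Math. \textbf{47} (1990), 423--429.

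\bibitem{Kl19} P.~Kleinhenz, \emph{Stabilization rates for the damped wave equation with H\"older-regular damping}, Comm. Math. Phys. \textbf{369} (2019), 1187--1205.

\bibitem{Kl22} P.~Kleinhenz, \emph{Decay rates for the damped wave equation with finite regularity damping}, Math. Res. Lett. \textbf{29} (2022).

\bibitem{RT74} J.~Rauch and M.~Taylor, \emph{Exponential decay of solutions to hyperbolic equations in bounded domains}, Indiana Univ. Math. J. \textbf{24} (1974), 79--86.

\bibitem{RSS19} J.~Rozendaal, D.~Seifert and R.~Stahn, \emph{Optimal rates of decay for operator semigroups on Hilbert spaces}, Adv. Math. \textbf{346} (2019), 359--388.

\bibitem{St17} R.~Stahn, \emph{Optimal decay rate for the wave equation on a square with constant damping on a strip}, Z. Angew. Math. Phys. \textbf{68} (2017), Art.~36.

\bibitem{Su23} C.~Sun, \emph{Sharp decay rate for the damped wave equation with convex-shaped damping}, Int. Math. Res. Not. IMRN (2023).

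\end{thebibliography}

\end{document}
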